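\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Hd}{\mathcal H^\delta}
\newcommand{\ridge}{\mathcal R}
\newcommand{\heat}{(\partial_t-\Delta)}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title{The least residual dimension \\ of a sphere packing in three-space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^3$ be bounded, open and connected, and let $P$ be a
packing of $\Omega$ by two or more balls. (Balls are open and round, and a
packing of $\Omega$ is a family of disjoint balls in $\Omega$, of arbitrary
radii.) The residual set $\Lambda(P)$ is the part of $\Omega$ that the balls
leave uncovered. Let
$$d=\inf_{\Omega,P}\ \dim_H\Lambda(P).$$
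The Apollonian packing of the unit ball starts with five mutually kissing
balls, one of them the exterior of the unit ball, and repeatedly adds every
ball that kisses four mutually kissing ones \cite{Boyd}. Let $\delta$ be the
Hausdorff dimension of its residual set.

\begin{theorem}\label{main}
Every residual set $\Lambda(P)$ has positive $\delta$-dimensional Hausdorff
measure. In particular,
$$d=\delta\approx 2.4739.$$
\end{theorem}

(The decimal value is a numerical estimate from \cite{BPP}, and the proof
does not use it.)

The question of whether the Apollonian construction is the most efficient way
to fill a region goes back to Melzak's work on disks \cite{Melzak}; see also
Wilker \cite{Wilker}, and \cite{DSV} for a related conjecture on limit sets.
Theorem~\ref{main} answers it for balls in space. The best published bound
that we know is due to Larman \cite{Larman67}, who showed that residual sets
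of disk packings have dimension at least $1.03$; see \cite{MN} for later
developments. Plane sections then give $d\ge2.03$, and in particular
$\delta>2$. No general bound for disks can give more than $2.306$ in this way,
because the planar Apollonian gasket has dimension $1.3056\ldots$ \cite{VW}.

\begin{remark}
The problem is often stated in terms of the radii. If $\Lambda(P)$ has volume
zero, then Theorem~\ref{main} implies that $\sum_{B\in P}r(B)^\delta=\infty$.
Otherwise the $\ep$-neighborhood of any compact subset of $\Lambda(P)$ would,
for small $\ep$, have volume at most $4\pi\sum\min(r^3,r^2\ep)$. This is
$o(\ep^{3-\delta})$ by dominated convergence, which forces
$\Hd(\Lambda(P))=0$. (Compare \cite{Larman66}.) For the Apollonian packing the
sum converges with every larger exponent \cite{Oh}. Thus $\delta$ is also the
least exponent of convergence of a packing that exhausts the volume of
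$\Omega$.
\end{remark}

Our setup resembles that of Kuperberg and Schramm on average kissing
numbers \cite{KS}. They measure balls by the caps that they occupy on auxiliary
spheres, and exploit a quantity which is the same for all kissing pairs,
whatever the radii. They also use conformal invariance to pass to a regular
packing of $S^3$, which they propagate by inversions. We work with
all of the conformally equivalent round metrics on $S^3$ at once. These metrics
are the views of $S^3$ from the points of hyperbolic $4$-space $\HH$, which we
take to be a sheet of the hyperboloid $\langle x,x\rangle=-1$ in $\R^{4,1}$.

Seen from $x\in\HH$, a ball $B$ is a cap of some angular radius $\alpha_B(x)$.
The function $s_B=\cot\alpha_B$ is linear. It is negative on the half-space
$H_B$ that abuts $B$, and $|s_B|$ is the hyperbolic sine of the distance to
$\partial H_B$. For linear functions $\ell=\langle\cdot,a\rangle$ and
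$\ell'=\langle\cdot,a'\rangle$, put $[\ell,\ell']=\langle a,a'\rangle$. Then
\begin{equation}\label{linear}
\Delta\ell=4\ell,\qquad \nabla\ell\cdot\nabla\ell'=\ell\ell'+[\ell,\ell'].
\end{equation}
For disjoint balls $B$ and $B'$,
\begin{equation}\label{pair}
[s_B,s_B]=1,\qquad [s_B,s_{B'}]\le-1,
\end{equation}
with equality if they kiss. This pair relation, in which the radii do not
appear, is the only way in which two balls interact in a Laplacian. We use it
to compare the balls that look largest from $x$ with five mutually kissing
balls.

The comparison is in the spirit of Slepian's inequality \cite{Slepian}, and it
requires the mixed second derivatives of a certain eigenfunction to be
non-positive. Proving this is the main work. The passage between eigenfunctions
and dimension comes from Patterson--Sullivan theory \cite{PS,Su84,Su87}, and
the use of heat flow to control the gradient of an eigenfunction is familiar
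from the hot spots problem \cite{AB}.

\section{The lower bound}

Let $P$ be an infinite packing, regarded as a packing in $S^3$. At each
$x\in\HH$, list the numbers $s_B(x)$, $B\in P$, in increasing order as
$s_1\le s_2\le\cdots$. Since the caps are disjoint, locally only finitely many
lie below any given bound. Since no two caps are complementary, $s_1+s_2>0$.
Put $\lambda=\delta(3-\delta)$.

\begin{theorem}\label{sub}
There is a bounded positive function $F$ on $\HH$, with locally Lipschitz
gradient, such that
\begin{enumerate}
\item[(a)] $\Delta F+\lambda F\ge0$ almost everywhere,
\item[(b)] $F=O(|s_1|^{-\delta})$ where $s_1<0$, and
\item[(c)] $F$ is bounded away from $0$ where $s_1=0$ and $s_2\ge1$.
\end{enumerate}
\end{theorem}

We construct $F$ in the next section. Here we deduce Theorem~\ref{main},
after recording a one-sided form of the Descartes--Soddy relation.

\begin{lemma}\label{soddy}
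Let $n\ge1$, and let $s_1,\dots,s_{n+2}$ be the cotangents of the radii of
disjoint caps in $S^3$, with sum $\sigma$. If $\sigma\ge ns_i$ for every $i$,
then $\sigma^2-n\sum s_i^2\ge2n$.
\end{lemma}

\begin{proof}
Put $c_i=\sigma-ns_i$ and $q=\sum c_is_i=\sigma^2-n\sum s_i^2$. By
(\ref{linear}) and (\ref{pair}),
$$0\le\Bigl|\sum c_i\nabla s_i\Bigr|^2
\le q^2+2\sum c_i^2-\Bigl(\sum c_i\Bigr)^2=q^2-2nq.$$
Hence $q\notin(0,2n)$. Shrink the larger caps continuously until all are as
small as the smallest. The hypotheses persist, and $q>0$ at the end. Therefore
$q\ge2n$ throughout.
\end{proof}

For $n=1$ the hypothesis always holds, and the conclusion reads
\begin{equation}\label{three}
s_1s_2+s_1s_3+s_2s_3\ge1.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $A\in P$. Since $\Omega$ is connected, there is a ball $B_0$ centered on
$\partial A$ whose closure lies in $\Omega$. If $P$ is finite, $\Lambda(P)$
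has interior points next to $\partial A$. So assume that $P$ is infinite, and
suppose that $\Hd(\Lambda(P))=0$.

Fix $x_0\in H_{B_0}$. For a ball $B$, let
$V_B=\sin^\delta\alpha_B=(1+s_B^2)^{-\delta/2}$, and let
$W=(\cosh\operatorname{dist}(\cdot,x_0))^{-3/2}$. By (\ref{linear}),
$$\Delta V_B+\lambda V_B=\frac{\delta(2-\delta)}{1+s_B^2}V_B\le0,\qquad
\Delta W\le-\tfrac94W\le-\lambda W.$$
Cover the compact set $\Lambda(P)\cap\overline{B_0}$ by small balls
$B_1,\dots,B_N$ for which $\sum_{j\ge1}V_{B_j}(x_0)$ is as small as we please.
Then $x_0$ lies in
$$G=H_{B_0}\setminus\bigcup_{j\ge1}\overline{H_{B_j}}.$$
Let $M=\sup F$ and $h=(F-M\sum_{j\ge0}V_{B_j})/W$. Since $V_B=1$ on
$\partial H_B$, we have $h\le0$ on $\partial G$. The ideal boundary of $G$ is a
compact subset of $\bigcup P$. By (b), and because $\delta>3/2$, it follows
that $\limsup h\le0$ at infinity in $G$. Finally, (a) gives
$\operatorname{div}(W^2\nabla h)\ge0$ where $h>0$. By the weak maximum
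principle, $h\le0$ on $G$. Refining the cover, we obtain
\begin{equation}\label{decay}
F(x_0)\le MV_{B_0}(x_0)\qquad\mbox{for every }x_0\in H_{B_0}.
\end{equation}

Let $B'$ be a tiny ball concentric with $B_0$. By (\ref{decay}), $F$ is
uniformly small on the connected set $\Pi=\partial H_A\cap H_{B'}$. On $\Pi$ we
have $s_1=0$, so $s_2<1$ by (c). By (\ref{three}), the relatively open sets
$\Pi\cap\{s_B<1\}$, for $B\in P$ other than $A$, are disjoint. Hence one of
them is all of $\Pi$, and $0<s_B<1$ there. But a linear function that is
bounded on a half-space of $\partial H_A$ vanishes on $\partial H_A$. This is a
contradiction.
\end{proof}

\begin{remark}
Sections by parallel $3$-planes, together with Eilenberg's coarea inequality,
show that for $n\ge3$ the residual set of a packing of a domain in $\R^n$ by
two or more balls has dimension at least $n-3+\delta\approx n-0.526$.
Theorem~\ref{main} also applies to a finite-volume hyperbolic $4$-manifold
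with non-empty totally geodesic boundary. Its limit set is the complement of
infinitely many disjoint balls, and so has dimension at least $\delta$.
\end{remark}

\section{Five kissing balls}

Take five congruent, mutually kissing balls in $S^3$, and call their linear
functions $y_1,\dots,y_5$. They are coordinates on $\R^{4,1}$. Put
$$\psi=\sum y_i,\qquad m_i=\psi-3y_i,\qquad
Q=\psi^2-3\sum y_i^2=\sum m_iy_i.$$
Inverting the Gram matrix (\ref{pair}) shows that $\HH=\{Q=6,\ \psi>0\}$. We
have $[m_i,y_j]=0$ for $i\ne j$, and
\begin{equation}\label{gram}
[m_i,m_i]=12,\quad [m_i,m_j]=[m_i,y_i]=[m_i,\psi]=-6,\quad[\psi,\psi]=-15.
\end{equation}
The function $\psi/\sqrt{15}$ is the hyperbolic cosine of the distance to the
point $o$ at which all $y_i$ are equal. Let
$$C=\{m_1\ge m_2\ge\dots\ge m_5\ge0\},\qquad D=\{m_1,\dots,m_5>0\},$$
both as subsets of $\HH$. Consecutive walls of $C$ meet at the angles $\pi/3$,
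$\pi/3$, $\pi/3$, $\pi/6$, and the other pairs are orthogonal. The angle
$\pi/6$ occurs along the plane $\ridge=\{m_4=m_5=0\}$, which we call the ridge.
Since $y_1+y_2$ is positive and null, there is a $c>0$ such that
\begin{equation}\label{m3}
m_3\ge\tfrac13(m_3+m_4+m_5)=y_1+y_2\ge c/\psi\qquad\mbox{on }C.
\end{equation}

The reflections in the walls of $C$ generate a discrete group $\Gamma$, which
contains all permutations of the coordinates. The orbit of the five balls is
the Apollonian packing \cite{Boyd,Maxwell}. The set $C\cap\{y_1\ge-1\}$ has
finite volume, and the limit set of $\Gamma$ is the complement of the packing.
We use the following theorem of Sullivan \cite{Su84,Su87}. If a discrete group
of isometries of $\HH$ has a finite-sided fundamental polyhedron and a limit
set of dimension $\delta>3/2$, then the bottom of the $L^2$ spectrum of
$-\Delta$ on the quotient is the simple eigenvalue $\delta(3-\delta)$. In the
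ball model its eigenfunction is
\begin{equation}\label{poisson}
\varphi(x)=\int\Bigl(\frac{1-|x|^2}{|x-\xi|^2}\Bigr)^\delta d\mu(\xi),
\end{equation}
for a finite positive measure $\mu$ on the limit set. (Torsion is removed by
passing to a subgroup of finite index.) From now on $\varphi$ is this function
for $\Gamma$.

We need some notation for the derivatives of a smooth $\Gamma$-invariant
function $f$. The Killing field
$$R_{ij}=m_j\frac\partial{\partial y_i}-m_i\frac\partial{\partial y_j}$$
rotates $\HH$ about the plane $m_i=m_j=0$. Hence $R_{ij}f$ is odd across each
of the six mirrors of $\Gamma$ through that plane. These include $m_i=0$,
$m_j=0$ and $m_i=m_j$. Where $m_5>0$, the functions $y_1,\dots,y_4$ are
coordinates on $\HH$, with partial derivatives $\partial_i=R_{i5}/m_5$. Put
$$u_i=\partial_if,\qquad w_{ij}=\partial_i\partial_jf,\qquad
q_i=\frac{u_i}{m_i},\qquad\theta_{ij}=\frac{w_{ij}}{m_im_j},$$
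and let all of these be $0$ if an index is $5$. By the oddness just noted,
$u_i$ and $w_{ij}$ extend smoothly to $\HH$ and are even across $m_5=0$.

There are more symmetric formulas on $D$. Extend $f$ to a homogeneous function
$U$ of degree $0$, let $e_i$ be the coordinate vectors, and put
$\ep_i=e_i/m_i$ and $p_i=dU(\ep_i)$. Implicit differentiation of $Q=6$ gives
\begin{equation}\label{form}
q_i=p_i-p_5,\qquad\theta_{ij}=\mathcal B(\ep_i-\ep_5,\ep_j-\ep_5),\qquad
\mathcal B=U''-\tfrac12p_5Q''.
\end{equation}

By an {\em array} we mean a family of numbers $E_{ij}=E_{ji}$, for distinct
$i,j\le5$, with $E_{i5}=0$. Formulas for arrays will refer to $i,j\le4$. For
four distinct indices with $i<j$ and $k<l$, define the {\em bracket}
$$E(ij|kl)=E_{ik}-E_{jk}-E_{il}+E_{jl}.$$
Exchanging the two pairs if necessary, we always assume that only $l$ can be
$5$. Let $K$ be the cone of arrays whose entries and brackets are all
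non-negative.

\begin{theorem}\label{signs}
For $f=\varphi$, in the interior of $C$,
$$q_1\ge q_2\ge q_3\ge q_4\ge0\qquad\mbox{and}\qquad-\theta\in K.$$
\end{theorem}

Granting this until Section~\ref{heat}, we build $F$. The idea is to enlarge
the smaller of the five largest caps to a common size, until five caps of the
resulting sizes can be made to kiss mutually.

\begin{proof}[Proof of Theorem~\ref{sub}]
Let $s_1\le\dots\le s_5$ come from five disjoint caps. For real $b$, put
$$y(b)=(\min(s_1,b),\dots,\min(s_4,b),b).$$
The function $m_5(y(b))=\sum_{i\le4}\min(s_i,b)-2b$ is concave, and it equals
$s_1+s_2>0$ on $[s_2,s_3]$. So it is positive exactly on an interval
$(b_-,b_+)$. There $Q(y(b))$ is strictly increasing, since its derivative is a
positive multiple of $m_5$. At $b_-=\max(0,-s_1)$ we have $Q\le0$. At the other
end there are two cases:
\begin{align*}
b_+&=s_1+s_2+s_3\le s_4,&
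Q&=6(s_1s_2+s_1s_3+s_2s_3);\\
b_+&=\tfrac12\textstyle\sum_{i\le4}s_i\ge s_4,&
Q&=\tfrac32\bigl(\textstyle(\sum_{i\le4}s_i)^2-2\sum_{i\le4}s_i^2\bigr).
\end{align*}
In both, $Q\ge6$ by Lemma~\ref{soddy}. Hence exactly one $b\in(b_-,b_+]$ has
$Q(y(b))=6$. It depends continuously on $s$, the point $y=y(b)$ lies in $C$,
and $b\le s_5$ by Lemma~\ref{soddy} with $n=3$. Define
$$\Phi(s)=\varphi(y),\qquad F(x)=\Phi(s_1(x),\dots,s_5(x)).$$

For $0\le k\le4$, let $C_k$ be the face $y_{k+1}=\dots=y_5$ of $C$, and write
$\varphi=\Phi_k(y_1,\dots,y_k)$ on $C_k$. These coordinates degenerate only
where $m_5=0$, which by (\ref{m3}) requires $k\ge3$. There $\varphi$ is even
across the boundary of the face, by a reflection if $k=4$ and by the half-turn
about $\ridge$ if $k=3$. So $\Phi_k$ is smooth up to the boundary of its
domain, and we extend it smoothly. On $C_k$ we have $u_i=0$ for $i>k$, and
$\partial_i\Phi_k=u_i$ for $i\le k$.

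Locally, $\HH$ is covered by finitely many closed sets, on each of which the
first $k$ balls are fixed and $s_k\le b\le s_{k+1}$. (Take $s_0=-\infty$.) On
such a set $F$ agrees with the smooth function $\Phi_k(s_1,\dots,s_k)$, whose
gradient there is
$$\sum_{i\le4}u_i(y)\nabla s_i.$$
This vector does not depend on how ties are broken. Indeed, if $s_i=s_{i+1}$
then $y_i=y_{i+1}$ and $u_i=u_{i+1}$, where $u_5=0$. It follows that $F$ has a
locally Lipschitz gradient, and that $\Delta F$ can be computed almost
everywhere from the smooth pieces. In the same way, $\Phi$ is non-decreasing in
each variable, because $u_i\ge0$.

By (\ref{linear}), on a piece,
\begin{equation}\label{slepian}
\Delta F(x)=\Delta\bigl(\Phi_k(y_1,\dots,y_k)\bigr)(y)
+\sum_{i\ne j}\bigl([s_i,s_j]+1\bigr)\,\partial_i\partial_j\Phi_k.
\end{equation}
We estimate the two terms for $y$ in the relative interior of $C_k$, which is
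enough by continuity.

At points of $C$ near $y$, sending the last $5-k$ variables of $\Phi$ to
infinity shows that $\varphi\le\Phi_k(y_1,\dots,y_k)$. By symmetry this holds
in a full neighborhood of $y$, with equality at $y$. So the first term of
(\ref{slepian}) is at least $\Delta\varphi(y)=-\lambda F(x)$.

Next, let $\bar\ep$ be the mean of $\ep_{k+1},\dots,\ep_5$. Just as in
(\ref{form}),
$$\partial_i\partial_j\Phi_k=m_im_j\,\mathcal B(\ep_i-\bar\ep,\ep_j-\bar\ep).$$
The last factor is the mean of $\mathcal B(\ep_i-\ep_a,\ep_j-\ep_{a'})$ over
$a,a'>k$. By symmetry these numbers equal $\theta_{ij}$ if $a=a'$, and
$\theta(i4|j5)$ otherwise. Both are non-positive by Theorem~\ref{signs}. By
(\ref{pair}), the sum in (\ref{slepian}) is non-negative, and (a) follows.

Monotonicity also gives $F\le\varphi(o)$, and $F\le\Phi_1(s_1)$ when $s_1<0$.
The face $C_1$ is a ray perpendicular to $y_1=0$ that ends inside the first
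ball, so (\ref{poisson}) gives (b). Finally, suppose that $s_1=0$ and
$s_2\ge1$. Then $y_1=0$, and $y_2\ge\sqrt{3/5}$ because $b\ge\psi/5$. Since
$m_2y_2\le Q=6$ and $\psi=m_2+\dots+m_5\le4m_2$, the point $y$ stays in a
compact set. This gives (c).
\end{proof}

\section{The signs of the derivatives}\label{heat}

Choose a smooth non-decreasing function $\chi$ that is $0$ on $(-\infty,-1]$
and $1$ on $[0,\infty)$. Let $f_0$ be the $\Gamma$-invariant function that
equals $\chi(y_1)$ on $C$. It is smooth, because $y_1>0$ on the wall $y_1=y_2$
and the other four reflections preserve $y_1$. Let $f=e^{t\Delta}f_0$.

\begin{theorem}\label{flow}
For every $t\ge0$, the function $f$ satisfies the inequalities of
Theorem~\ref{signs}.
\end{theorem}

Since $f_0\in L^2(C)$, the spectral theorem and elliptic regularity show that
$e^{\lambda t}f$ converges, locally with all derivatives, to a positive
multiple of $\varphi$. So Theorem~\ref{signs} follows.

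Fix a time interval $[0,t_0]$. Call a smooth function on $\HH\times[0,t_0]$
{\em tempered} if each of its derivatives is bounded by a multiple of some
power of $\psi$. The function $f$ is tempered, because $f_0$ has bounded
derivatives, and heat flow commutes with Killing fields and preserves such
bounds. If a tempered function vanishes on a hyperplane $\ell=0$, then its
quotient by $\ell$ is tempered, by Taylor's formula. Thus $u_i$ and $w_{ij}$
are tempered. We also note that, by (\ref{linear}), a product
$Z=\ell_1\cdots\ell_n$ of linear functions satisfies
\begin{equation}\label{product}
\frac{\Delta Z}Z=n(n+3)+\sum_{a\ne b}\frac{[\ell_a,\ell_b]}{\ell_a\ell_b}.
\end{equation}

We begin with the first derivatives, for which the argument is simpler. The
second derivatives will be handled by the same three steps.

\begin{proof}[Proof that $q_1\ge\dots\ge q_5=0$]
For $i<j$, put $Z_{ij}=m_im_j(m_i-m_j)$ and
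$$\kappa_{ij}=\frac{R_{ij}f}{Z_{ij}}=\frac{p_i-p_j}{m_i-m_j}
=\frac{q_i-q_j}{m_i-m_j}.$$
We must show that each of the ratios $X=-\kappa_{ij}$ is non-positive on $C$.
They are tempered, and non-positive on $C$ at time $0$. So there are constants
$c$ and $L\ge1$ such that
\begin{equation}\label{apriori}
X\le ct\psi^{L-1}\qquad\mbox{on }C\setminus\ridge.
\end{equation}
Suppose that some $X$ is positive somewhere.

\smallskip{\em Step 1: A worst point.}
Let $\Psi_0=e^{Nt}\psi^L$, where $N=L^2+15L+56$. Let $Z$ be any product of at
most six factors of the form $m_i$ or $m_i-m_j$ with $i<j$. Each factor $\ell$
has $[\ell,\psi]\le0$, and $[\psi,\psi]<0$. Therefore, in the interior of $C$,
$$\heat(Z\Psi_0)\ge\Psi_0(56Z-\Delta Z).$$
Choose $\ep>0$ so that $X/\Psi_0>\ep$ somewhere. By (\ref{apriori}), this can
happen only at times bounded away from $0$, and only in a compact part of $C$.
Let $S$ be a compact neighborhood in $C$ of that part.

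We now add a barrier at the ridge. The function $\rho=m_4^2+m_4m_5+m_5^2$ is
even across the four walls of $C$ that meet $C\cap\ridge$. With an invariant
cutoff we obtain a $\Gamma$-invariant function $\beta\ge0$ which is smooth near
$S\setminus\ridge$ and equals $\sqrt{-\log\rho}$ near $S\cap\ridge$. We claim
that
$$\Delta\beta+2\nabla\log(Z\Psi_0)\cdot\nabla\beta$$
is bounded above on $S$. Away from the ridge this holds because $\beta$ is even
across the zero set of each factor of $Z$. Near the ridge, $\Delta\log\rho=6$
and $|\nabla\log\rho|^2=4+36/\rho$, so $\Delta\beta\le-9/(\rho\beta^3)$. The
quotient $\nabla\ell\cdot\nabla\rho/\ell$ equals $2\rho+18$ for
$\ell=m_4,m_5,m_4-m_5$, and $2\rho$ for $\ell=m_i-m_j$ with $j\le3$, so these
factors contribute negative terms. The remaining factors stay away from $0$ and
contribute $O(\rho^{-1/2})$. This proves the claim.

Put $\Psi=(1+\eta\beta)\Psi_0$. For small $\eta>0$ we still have $X/\Psi>\ep$
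somewhere, and
\begin{equation}\label{barrier}
\heat(Z\Psi)\ge\Psi(55Z-\Delta Z)
\end{equation}
at the points of $S$ interior to $C$. The supremum of $X/\Psi$, over all of the
ratios, is now attained at a point $(y^*,t^*)$ with $t^*>0$ and
$y^*\notin\ridge$. Let $\nu$ be this supremum times $\Psi$. Then all ratios are
at most $\nu$ on $C$, and for one of them the function $g=\nu-X$ vanishes at
$(y^*,t^*)$.

\smallskip{\em Step 2: The case $m_5(y^*)>0$.}
Permutations of the coordinates preserve $\nu$ and permute the ratios. Hence
$g\ge0$ on all of $D$, and $y^*$ is an interior minimum. Let $Z$ be the
denominator $Z_{ij}$ of $X$. Then $ZX$ solves the heat equation, and
$\Delta Z/Z=18-48/(m_im_j)$ by (\ref{product}). So (\ref{barrier}) gives
$\heat(Zg)\ge\nu Z$. In other words, in the interior of $C$ near $y^*$,
\begin{equation}\label{touch}
\partial_tg-\Delta g-2\sum_\ell\frac{\nabla\ell\cdot\nabla g}\ell\ge\nu+O(g),
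\end{equation}
where $\ell$ runs over the factors of $Z$. Pass to the limit at $(y^*,t^*)$.
There $\partial_tg\le0$, $\nabla g=0$, and the Hessian of $g$ is non-negative.
If $\ell(y^*)\ne0$, its term tends to $0$. If $\ell(y^*)=0$, then $g$ is even
across $\ell=0$, and $\nabla\ell\cdot\nabla g/\ell$ tends to the second normal
derivative of $g$. So the left side has a non-positive limit, while the right
side has a positive one.

\smallskip{\em Step 3: The case $m_5(y^*)=0<m_4(y^*)$.}
On the wall $m_5=0$, let a prime denote the derivative along $\frac16\nabla
m_5$. This direction leads into $C$, since it is tangent to the other walls
through $y^*$. Put $z_i=m_i-m_5$. Then $\nu'=-L\nu/\psi<0$, $m_5'=2$, and for
$i,j\le4$,
$$m_i'=-1,\qquad z_i'=-3,\qquad u_i'=w_{ij}'=0.$$
The sequence $E_i=\nu z_i+q_i$ is non-increasing and ends with $E_5=0$. With
$h_i=1/m_4-1/m_i$, we have on the wall
$$E_i'=\nu'z_i+E_i/m_4-(4\nu+h_iE_i)\qquad(i\le4).$$
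The expression in parentheses is non-negative and non-increasing in $i$. Since
$g=(E_i-E_j)/(z_i-z_j)$, and the logarithmic derivative of the denominator is
bounded near $y^*$, we obtain
\begin{equation}\label{wall}
g'\le\nu'+O(g).
\end{equation}
This holds at generic points of the wall near $y^*$, and so at $y^*$ by
continuity. Hence $g$ takes negative values in $C$. Both cases are therefore
impossible.
\end{proof}

By symmetry, $R_{ij}f$ is a non-negative solution of the heat equation on the
whole convex set $D\cap\{m_i>m_j\}$. It is not identically zero at time $0$. By
the strong maximum principle and Hopf's boundary lemma,
\begin{equation}\label{hopf}
\kappa_{ij}>0\qquad\mbox{on $D$, for }t>0.
\end{equation}
Differentiating $u_4=m_4z_4\kappa_{45}$ gives
\begin{equation}\label{corner}
w_{34}=-3m_3\kappa_{45}\qquad\mbox{where }m_4=m_5>0.
\end{equation}

\begin{lemma}\label{cone}
An array with non-negative brackets and $E_{34}\ge0$ lies in $K$. The cone $K$
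is closed under entrywise products, and it contains $(a_ia_j)$ and $(a_i+a_j)$
whenever $a_1\ge\dots\ge a_4\ge0$.
\end{lemma}

\begin{proof}
The brackets with $l=5$ say that the entries are non-increasing in each index,
which gives the first statement. For $E\in K$, the $2\times2$ matrix with rows
$i,j$ and columns $k,l$ is therefore a non-negative combination of the
indicators of its four upper left rectangles. Such combinations have
non-negative brackets and are closed under products. The last statement is
immediate.
\end{proof}

\begin{proof}[Proof that $-\theta\in K$]
We compare $\theta$ with the array $\theta^\circ_{ij}=z_iz_j+m_5z_4$, for which
$$\theta^\circ(ij|kl)=(m_i-m_j)(m_k-m_l),\qquad\theta^\circ_{34}=m_3z_4.$$
By Lemma~\ref{cone}, it is enough to show that the ratios
$$X_{ij|kl}=\frac{\theta(ij|kl)}{\theta^\circ(ij|kl)},\qquad
X_{34}=\frac{\theta_{34}}{\theta^\circ_{34}}$$
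are non-positive. They vanish at time $0$.

\smallskip{\em The equations.}
Let $\mathcal E=\sum_{i\le4}y_i\partial_i$. By (\ref{linear}),
$\Delta=\mathcal E^2+3\mathcal E+\sum_{i,j\le4}[y_i,y_j]\partial_i\partial_j$.
Differentiating the heat equation yields
$$\heat u_i=(2\mathcal E+4)u_i,\qquad\heat w_{ij}=(4\mathcal E+10)w_{ij}.$$
With (\ref{gram}), it follows that for $i,j\le4$,
\begin{equation}\label{sources}
\heat\bigl((m_i-m_j)u_k\bigr)=12(w_{ik}-w_{jk}),\qquad
\heat(m_5^2w_{34})=-24w_{34}.
\end{equation}

For $X=X_{ij|kl}$, take $Z=Z_{ij}Z_{kl}$. Since $R_{kl}f=m_lu_k-m_ku_l$ and
$R_{ij}m_k=R_{ij}m_l=m_j-m_i$,
\begin{equation}\label{T}
\begin{split}
ZX&=m_l(m_jw_{ik}-m_iw_{jk})-m_k(m_jw_{il}-m_iw_{jl})\\
&=R_{ij}R_{kl}f+(m_i-m_j)(u_k-u_l).
\end{split}
\end{equation}
Killing fields commute with $\Delta$, so
\begin{equation}\label{Teq}
\heat(ZX)=12\,w(ij|kl).
\end{equation}
By (\ref{product}),
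$$\Delta Z=54Z-12\,\theta^\circ(ij|kl)
\bigl(4m_im_j+4m_km_l+(m_i+m_j)(m_k+m_l)\bigr).$$
Let $w^\circ_{ab}=m_am_b\theta^\circ_{ab}$. Its first summand
$(m_az_a)(m_bz_b)$ has bracket
$\theta^\circ(ij|kl)(m_i+m_j-m_5)(m_k+m_l-m_5)$. Its second summand has bracket
$\theta^\circ(ij|kl)m_5z_4$ if $l\le4$, and $(m_i-m_j)m_km_5z_4$ if $l=5$. In
either case this is at most $\theta^\circ(ij|kl)m_km_l$ on $C$. Hence
\begin{equation}\label{super}
\Delta Z+12\,w^\circ(ij|kl)\le54Z.
\end{equation}

For $X=X_{34}$, take $Z=m_3^2m_4z_4m_5^2$, so that $ZX=m_5^2w_{34}$. Dropping
two negative terms from (\ref{product}) gives
\begin{equation}\label{super34}
\frac{\Delta Z}Z\le54+\frac{24}{m_5^2}+\frac{24}{m_3^2}-\frac{24}{m_3m_4}
+\frac{36}{m_4z_4}-\frac{72}{m_5z_4}\le54+\frac{24}{m_5^2}.
\end{equation}

\smallskip{\em Step 1.}
We first verify (\ref{apriori}). The function $R_{45}f$ vanishes on six mirrors
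through $\ridge$. So $u_4$ vanishes to fifth order along $\ridge$, and each
$w_{a4}$ to third order. In $C$, the distance to $\ridge$ is $O(m_4)$.

The tempered function (\ref{T}) vanishes where $m_i=m_j$, where $m_k=m_l$, and,
if $l=5$, where $m_5=0$. Divide it by these two or three linear functions. The
quotient is tempered and vanishes on $C$ at time $0$. If $4$ is among the
indices, it also vanishes on $\ridge$, because each term in the first line of
(\ref{T}) contains $m_4$ or some $w_{a4}$, and contains $w_{a4}$ when
$(k,l)=(4,5)$. It remains to divide by some of $m_1,\dots,m_4$, and
(\ref{apriori}) follows for $X_{ij|kl}$ by (\ref{m3}).

For $X_{34}$, drop a perpendicular from a point of $C$ to the wall $m_4=m_5$.
It stays in $C$, its length is $O(z_4)$, and $m_4$ and $\psi$ do not increase
along it. At its foot, $w_{34}\le0$ by (\ref{corner}). Along it,
$|\nabla w_{34}|$ is at most a multiple of $tm_4$ times a power of $\psi$. This
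gives (\ref{apriori}) for $X_{34}=w_{34}/(m_3^2m_4z_4)$.

The ratios $X_{ij|kl}$ are smooth on $C\setminus\ridge$. So is $X_{34}$, except
on the wall $m_4=m_5>0$, near which it is negative for $t>0$ by (\ref{hopf})
and (\ref{corner}). If some ratio is positive somewhere, the earlier Step~1
therefore provides $\nu$, $g=\nu-X$ and $(y^*,t^*)$. By Lemma~\ref{cone}, the
array $E=\nu\theta^\circ-\theta$ lies in $K$ on $C\setminus\ridge$.

\smallskip{\em Step 2.}
Let $m_5(y^*)>0$, and suppose first that $X=X_{ij|kl}$. By (\ref{form}), $X$ is
the case $a=5$ of the function
$$X^a_{ij|kl}=\frac{U''(\ep_i-\ep_j,\ep_k-\ep_l)}{(m_i-m_j)(m_k-m_l)}
-\frac{p_a}{m_im_jm_km_l}.$$
These functions are smooth on $D$, and permutations of the coordinates permute
them. On $C\cap D$ they are all at most $\nu$, because $p_a\ge p_5$. Hence
$g\ge0$ on $D$.

If $l=5$, then $m_k\ne m_5$ at $y^*$. Indeed, $\nu$ and
$X^5_{ij|k5}+X^k_{ij|k5}$ are even across $m_k=m_5$, while
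$X^5_{ij|k5}-X^k_{ij|k5}$ has a non-zero normal derivative there by
(\ref{hopf}). So $g$ has no critical point on that mirror. Consequently $g$ is
even across every factor of $Z$ that vanishes at $y^*$. The array
$\nu w^\circ-w=(m_am_bE_{ab})$ lies in $K$ by Lemma~\ref{cone}. Thus
(\ref{barrier}), (\ref{Teq}) and (\ref{super}) give
$$\heat(Zg)\ge\nu Z+12(\nu w^\circ-w)(ij|kl)\ge\nu Z.$$
Since $\Delta Z/Z$ is bounded near $y^*$, we arrive at (\ref{touch}), which is
impossible as before.

Suppose next that $X=X_{34}$. Then $z_4(y^*)>0$, so no factor of $Z$ vanishes at
$y^*$. On $C$ we have
$$\theta_{ab}\le\nu\bigl(z_az_b+m_5\min(z_1,\dots,z_4)\bigr)
\qquad\mbox{for distinct }a,b\le4.$$
This system of inequalities is invariant under permutations of the first four
coordinates, so it holds near $y^*$, and it implies that $g\ge0$ there. By
(\ref{barrier}), (\ref{sources}) and (\ref{super34}),
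$$\heat(Zg)\ge\nu Z-24Zg/m_5^2,$$
and we again arrive at (\ref{touch}).

\smallskip{\em Step 3.}
Let $m_5(y^*)=0<m_4(y^*)$. On the wall $m_5=0$,
$$\theta_{ab}'=\Bigl(\frac1{m_a}+\frac1{m_b}\Bigr)\theta_{ab},\qquad
\theta^\circ_{ab}=m_am_b,\qquad(\theta^\circ_{ab})'=2m_4-3m_a-3m_b.$$
Therefore
$$E_{ab}'=\nu'\theta^\circ_{ab}+\frac2{m_4}E_{ab}
-\nu(4m_a+4m_b-2m_4)-(h_a+h_b)E_{ab}.$$
The two arrays that are subtracted lie in $K$ by Lemma~\ref{cone}. Take the
bracket or entry that defines $X$, and divide by the same bracket or entry of
$\theta^\circ$, whose logarithmic derivative is bounded near $y^*$. The result
is (\ref{wall}), which is impossible. So no ratio is positive. This proves
Theorem~\ref{flow}, and with it Theorems~\ref{signs}, \ref{sub} and~\ref{main}.
\end{proof}

\begin{remark}
For $n+2$ kissing balls in $S^n$, the last dihedral angle of $C$ has squared
cosine $n/(2n-2)$. When $n\ge4$ this angle is not a submultiple of $\pi$, so
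$C$ is no longer a fundamental domain of a reflection group. We do not
determine the least residual dimension in those cases.
\end{remark}

\end{document}
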